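\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\Hot}{\mathrm{Hot}}
\newcommand{\HoGr}[1]{#1\mbox{\rm -Ho-Gr}}
\newcommand{\HoTop}[1]{#1\mbox{\rm -Ho-Top}}
\newcommand{\HoX}[1]{#1\mbox{\rm -Ho-}\mathcal X}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sy}{\mathfrak S_3}
\newcommand{\ul}{\underline}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\St}{St}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf\boldmath #1}\par\nobreak\smallskip}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1:}\ \itshape}{\par\medskip}
\newenvironment{pf}{\par\noindent{\bf Proof:}\ }{\hfill$\diamondsuit$\par\medskip}

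\begin{document}

\begin{center}
{\large\bf\boldmath All adjunctions between the homotopy category of $n$-groupoids\\
and that of $n$-truncated spaces or stacks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{Introduction:}

Tamsamani [Ta] proved that geometric realization $|\ |$ and the Poincar\'e $n$-groupoid $\Pi_n$ are inverse equivalences between the homotopy category $\HoGr n$ of weak $n$-groupoids and the homotopy category $\HoTop n$ of $n$-truncated spaces. This gives one adjoint pair between two ordinary categories. We find all such pairs and all morphisms between them, and we allow spaces to be replaced by stacks on any site.

Let $\X$ be an $\infty$-topos [Lu], and let $\HoX n$ be the homotopy category of its $n$-truncated objects. When $\X$ is the $\infty$-topos of spaces, this is $\HoTop n$. For $n=\infty$ we take all objects of $\X$, and $\HoGr\infty$ means the homotopy category of Kan complexes. The constant stack on a space or set $X$ is written $\ul X$, and a \emph{summand} is a complemented subobject.

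\begin{stm}{Theorem (0)}
Let $1\le n\le\infty$ and let $\X$ be any $\infty$-topos.

(i) A functor $\HoGr n\to\HoX n$ has a right adjoint if and only if it is isomorphic to
\[
L_{A_1,A_0}:\ \Phi\longmapsto \bigl(A_1\times\ul{|\Phi|}\bigr)\ \sqcup\ \bigl(A_0\times\ul{\pi_0\Phi}\bigr)
\]
for some objects $A_1,A_0$ of $\HoX n$. These objects are unique up to isomorphism, and the right adjoint is $Y\mapsto \Pi_n\Map(A_1,Y)\times\pi_0\Map(A_0,Y)$.

(ii) The natural transformations $L_{A_1,A_0}\to L_{A'_1,A'_0}$ correspond bijectively to the pairs $(f,C)$, where $f:A_1\sqcup A_0\to A'_1\sqcup A'_0$ is a morphism of $\HoX n$ and $C$ is a summand of $A_1\cap f^{-1}(A_1')$.
\end{stm}

For connected $\Phi$, the transformation $L\to L'$ attached to $(f,C)$ is $f\times\id$ on $C\times\ul{|\Phi|}$. On the complement it is the composite $L\Phi\to L(*)\xrightarrow{f}L'(*)\to L'\Phi$.

\begin{stm}{Corollary (0.1)}
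Let $1\le n\le\infty$.

(a) Up to isomorphism, exactly two left adjoints $\HoTop n\to\HoGr n$ preserve the terminal object, namely $\Pi_n$ and $\pi_0$. The functor $\Pi_n$ has exactly two endomorphisms, and only the identity is invertible.

(b) The only full replete subcategories of $\HoGr n$ that are both reflective and coreflective are the category of sets and $\HoGr n$ itself.

(c) Every biclosed monoidal structure on $\HoGr n$ is cartesian.

(d) For $m<n$, every left adjoint $\HoGr m\to\HoX n$ factors through $\pi_0$.
\end{stm}

Tamsamani's equivalence has been placed in the setting of model categories by Simpson [Si], and extended to other multisimplicial models by Blanc and Paoli [BP]. The results closest to Theorem (0) are the universal properties of the homotopy theory of spaces proved by Heller [He], Dugger [Du], Cisinski [Ci] and Lurie [Lu, 5.1.5.6]. They say that a functor preserving homotopy colimits is determined by its value on the point, as in the theorem of Eilenberg and Watts for modules [Ei], [Wa]. All of them require the functor to be given on an enhancement: a derivator, a model category or an $\infty$-category. In our situation they produce the functors $L_{A_1,\emptyset}$.

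Theorem (0) assumes no enhancement, and no compatibility with homotopy pushouts. It shows that the summand $A_0\times\ul{\pi_0\Phi}$ is the only obstruction to lifting a left adjoint to the $\infty$-categories. For $n=\infty$, the special case of (a) in which the functor is an equivalence is the ``inspiring assumption'' of Grothendieck [Gr, \S28], of which enhanced versions appear in [TV] and [Ci].

The proof has three steps. We first determine the right adjoint on classifying objects of groups. Tests against the symmetric group $\Sy$ bound its size, and a group $G$ is then recovered from the extensions $M\rtimes G$. Next we compute the left adjoint on the spaces $BG$ by mapping into wreath products, which is a nonabelian use of the idea behind Shapiro's lemma. Finally the theorem of Kan and Thurston [KT] takes us from the spaces $BG$ to all spaces.

We write $\Hot$ for the unpointed homotopy category of spaces, $\tau_n$ for $n$-truncation, and $[\ ,\ ]$ for morphisms in a homotopy category. Connected spaces are nonempty. A map between connected spaces acts on homotopy groups once a pointed representative is chosen, and two choices differ by the action of the fundamental group of the target.

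\head{(1).--- SOME RESULTS OF Kan--Thurston, Barr AND Kurosh:}

\begin{stm}{Theorem (1.1)}
(i) For every pointed connected space $X$ there is a map $t:TX\to X$, natural in $X$, such that $TX$ is connected and aspherical and $t$ is acyclic, that is, an isomorphism on homology for all local coefficient systems on $X$.

(ii) Let $t:W\to X$ be an acyclic map of connected spaces. For every space $Y$, the map $[X,Y]\to[W,Y]$ is injective, and its image consists of the maps that kill $\ker\pi_1(t)$.
\end{stm}

\begin{pf}
See [KT, Theorem 1.1] and [HH, \S3].
\end{pf}

\begin{stm}{Proposition (1.2)}
Let $L,L'$ be functors from $\Hot$ to some category, both having right adjoints. Every natural transformation $\theta$ between their restrictions to the full subcategory of spaces $BG$ extends uniquely to $\Hot$. In particular, isomorphisms extend to isomorphisms.
\end{stm}

\begin{pf}
Let $X$ be connected. By (1.1), the map $t:TX\to X$ is the joint coequalizer in $\Hot$ of the loops $S^1\to TX$ lying in $\ker\pi_1(t)$, the constant loop included. Left adjoints preserve this colimit, and $\theta$ is defined on $S^1$ and on $TX$. So there is a unique $\theta_X$ with $\theta_X L(t)=L'(t)\theta_{TX}$, and it is the given one if $X$ is aspherical.

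A morphism $X\to X'$ of connected spaces has a pointed representative, so it is covered by a map $TX\to TX'$. Since $L(t)$ is an epimorphism, $\theta_X$ is natural in $X$. Finally, every space is the coproduct of its components, and $L,L'$ preserve coproducts.
\end{pf}

The next result lets us use ordinary group theory in a topos. When $\X$ is the $\infty$-topos of spaces, it amounts to arguing one component at a time.

\begin{stm}{Theorem (1.3)}
(i) For every Grothendieck topos $\E$ there are a complete Boolean algebra $\BB$ and a geometric morphism $p:\Sh(\BB)\to\E$ such that $p^*$ is conservative.

(ii) The topos $\Sh(\BB)$ is equivalent to the category of sets of the Boolean-valued model $V^{\BB}$. In this model every theorem of ZFC has truth value $1$, and the truth value of an existential statement is attained by a witness.
\end{stm}

\begin{pf}
Part (i) is Barr's theorem [MM, IX.9]. For (ii) see [Be, Chapter 1 and Appendix].
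\end{pf}

Here is the group theory that we shall use. Part (i) is the classical freeness of comonoids in groups, for which see Kan [Ka]. We write $\Sy=\Z/3\rtimes\Z/2$.

\begin{stm}{Lemma (1.4)}
Let $P$ be a group.

(i) Suppose there is a homomorphism $\mu:P\to P*P$ whose composites with the two projections to $P$ are inner automorphisms. Then $P$ is free.

(ii) Suppose $P$ is free and there is a homomorphism $\varphi:P\to\Z/2$ all of whose lifts to $\Sy$ are conjugate. Then $P$ has rank at most $1$.

(iii) Suppose $P$ is free and nontrivial. Let $i_1,i_2:P\to P_2$ and $h:P_2\to P*P$ be homomorphisms such that $hi_1$ and $hi_2$ are conjugate to the first and second inclusions. Then there is a surjection $f:P_2\to\Sy$ such that $fi_1$ and $fi_2$ are each conjugate to a homomorphism into $\Z/2$.
\end{stm}

\begin{pf}
(i) Since $P*P\to P\times P$ is onto, we can conjugate $\mu$ so that both composites are the identity. Each conjugate of one of the two factors is killed by a projection, so it meets $\mu(P)$ trivially. By the Kurosh subgroup theorem, $P\cong\mu(P)$ is free.

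(ii) If the rank is $r$, there are $3^r$ lifts, and each has at most $6$ conjugates.

(iii) Choose a surjection $P\to\Z/2$. The image of $P_2$ in the infinite dihedral group $\Z/2*\Z/2$ contains two distinct reflections. So this image is itself infinite dihedral, and it maps onto $\Sy$. The images of $i_1(P)$ and $i_2(P)$ in $\Sy$ have order at most $2$.
\end{pf}

\head{(2).--- THE FUNCTORS $\lambda$ AND $Q$:}

We use the following standard facts [Lu, \S\S6.1.3, 6.4.1, 7.2.1, 7.2.2]. The $0$-truncated objects of $\X$ form a Grothendieck topos $\E$. We write $1$ for the terminal object and $\Gamma$ for global sections. The functor $\G\mapsto B\G$ is an equivalence from groups in $\E$ to pointed $1$-truncated objects with $\tau_0=1$. A map to $B\G$ is called \emph{trivial} if it factors through the base point up to homotopy.

A $\G$-torsor $Y'\to Y$ is the pullback of the base point along a map $c:Y\to B\G$. Equivalently, $\G$ acts on $Y'$ with homotopy quotient $Y$. For a $\G$-module $M$, the quotient of $BM$ is $B(M\rtimes\G)$. For an ordinary group $G$ we have $B\ul G=\ul{BG}$, and actions of $\ul G$ are the same as coherent actions of $G$.

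If $\tau_0W=1$, the loop space of $\Map(W,B\G)$ at the trivial map is the discrete group $\Gamma\G$. The fibre sequence of mapping spaces therefore gives a bijection
\begin{equation}\label{lift}
[W,Y']/\Gamma\G\ \cong\ \{f\in[W,Y]\mid cf\text{ is trivial}\}.
\end{equation}

From here until the conclusion, $\cH=\HoX n$, and $L:\Hot\to\cH$ is a functor with a right adjoint $R$. Put $A=L(*)$, and let $\varepsilon:LX\to A$ be induced by $X\to *$. If $X$ is connected, the unique morphism $*\to X$ of $\Hot$ induces a section $\iota:A\to LX$ of $\varepsilon$. We have $\pi_0RY=[A,Y]$, and we write $R_aY$ for the component of $a\in[A,Y]$. For connected $X$,
\begin{equation}\label{comp}
[X,R_aY]=\{f\in[LX,Y]\mid f\iota=a\}.
\end{equation}
The null class corresponds to $a\varepsilon$.

\begin{stm}{Proposition (2.1)}
For connected $X$, the map $\varepsilon$ induces an isomorphism $\tau_0LX\cong\tau_0A$.
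\end{stm}

\begin{pf}
First let $X=S^k$ with $k\ge1$. Then $D_0=\tau_0A$ is a retract of $D=\tau_0LS^k$. Form $W=D\sqcup_{D_0}D$ in $\E$. Let $p_j:W\to D$ be the identity on the $j$-th copy of $D$ and the retraction onto $D_0$ on the other copy.

The two obvious maps $u_1,u_2:LS^k\to W$ agree on $A$, so their adjoints land in one component of $RW$. Choose pointed representatives and add them in $\pi_k$ (multiply them if $k=1$). The adjoint of the result gives a map $v:D\to W$. The adjoints of $p_1u_2$ and $p_2u_1$ are null, so $p_1v=p_2v=\id_D$. Now $D$ is covered by the preimages under $v$ of the two copies of $D$. On the first preimage $p_2v$ takes values in $D_0$, and on the second $p_1v$ does. Hence $D=D_0$.

It follows that $[S^k,RD']=[*,RD']$ for every $D'$ in $\E$ and every $k\geq 1$. Thus the components of $RD'$ are contractible, and $[LX,D']=[A,D']$ for every connected $X$.
\end{pf}

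\noindent{\bf Remark (2.2):} We may assume that $\tau_0A=1$. Indeed, put $D_0=\tau_0A$. Mapping spaces into $D_0$ are discrete, so the homotopy category of $n$-truncated objects of the $\infty$-topos $\X_{/D_0}$ is the slice $\cH/D_0$. The functor $L$ lifts to this slice by means of $\varepsilon$. By (2.1) and \eqref{comp}, the lift has a right adjoint: it sends $Y\to D_0$ to the union of the components $R_aY$ for which $a$ is a map over $D_0$. The forgetful functor preserves the form of the functors $L_{A_1,A_0}$, so it is enough to treat the lift.

\medskip
We assume $\tau_0A=1$ until the conclusion. Then $\tau_0LX=1$ for all connected $X$.

Let $\Out(\E)$ be the category of groups in $\E$, with homomorphisms taken up to conjugation by global sections of the target. Let $Q\G$ be the component of the trivial map in $R(B\G)$. This defines a functor $Q$ from $\Out(\E)$ to the connected objects of $\Hot$.

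The functor $Q$ has a left adjoint $\lambda$. To see this, let $X$ be connected and define the group $\lambda X$ by $B(\lambda X)=\tau_1(1\sqcup_ALX)$, the pushout being formed in $\X$ along $\iota$. The map $\Map(1,B\G)\to\Map(A,B\G)$ is an equivalence on the components of the trivial maps. So classes of maps $LX\to B\G$ trivial on $A$ are the same as classes of maps $B(\lambda X)\to B\G$ trivial on the base point. With \eqref{comp} this gives, naturally in $\G$,
\begin{equation}\label{adj}
[X,Q\G]=\Hom(\lambda X,\G)/\Gamma\G .
\end{equation}

If $M$ is abelian, then $QM$ is a connected H-space, because $Q$ preserves products. Its fundamental group therefore acts trivially on its homotopy groups, and their addition is induced by that of $M$. So there are natural isomorphisms of groups
\begin{equation}\label{ab}
\pi_kQM=\Hom(\lambda S^k,M)\qquad(k\ge1).
\end{equation}

We do not know at this stage that $R$ preserves fibre sequences. The next lemma is the substitute.

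\begin{stm}{Lemma (2.3)}
Let $Y'\to Y$ be a $\G$-torsor, with $Y$ in $\cH$. Let $a'\in[A,Y']$ have image $a\in[A,Y]$ and stabilizer $\St(a')\subset\Gamma\G$.

(i) For connected $X$, the map $[X,R_{a'}Y']/\St(a')\to[X,R_aY]$ is injective. Its image consists of the classes that become null in $[X,Q\G]$.

(ii) For $k\ge1$, the sequence $1\to\pi_kR_{a'}Y'\to\pi_kR_aY\to\pi_kQ\G$ is exact.
\end{stm}

\begin{pf}
(i) Apply \eqref{lift} to $W=LX$ and to $W=A$. Suppose that $f\in[LX,Y]$ satisfies $f\iota=a$ and has a lift $f'$. Then $f'\iota$ is a translate of $a'$, so some translate of $f'$ restricts to $a'$. Two lifts that restrict to $a'$ differ by an element of $\St(a')$. Now use \eqref{comp}.

(ii) The null class is fixed by $\St(a')$. So (i) with $X=S^k$ shows that the first map is injective and that the composite is trivial. Let $K$ be the kernel of the second map. By (i), the tautological map $\bigvee_KS^k\to R_aY$ lifts to $R_{a'}Y'$ up to free homotopy. The image of the first map therefore contains $\alpha\cdot K$ for some $\alpha\in\pi_1R_aY$, and $\alpha\cdot K=K$.
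\end{pf}

\head{(3).--- THE SPACES $Q\G$ AND $B\Gamma\G$ IN Hot:}

Put $N=\lambda S^1$ and $\rho\G=\pi_1Q\G$. Thus $\rho$ is a functor $\Out(\E)\to\Out(\mathrm{Set})$. Fix $p:\Sh(\BB)\to\E$ as in (1.3).

\begin{stm}{Proposition (3.1)}
In $V^{\BB}$ the group $p^*N$ is free of rank at most $1$. For $k\ge2$ the group $\lambda S^k$ is trivial. Consequently every space $Q\G$ is aspherical.
\end{stm}

\begin{pf}
The functor $p^*\lambda$, with values in $\Out(\Sh(\BB))$, is left adjoint to $Q'=Qp_*$. Fix $k\geq1$, and put $P=p^*\lambda S^k$ and $P_2=p^*\lambda(S^k\vee S^k)$. Let $i_1,i_2:P\to P_2$ represent the two inclusions. In this proof we omit the underline on constant groups.

The two inclusions $P\to P*P$ give two maps from $S^k$ to the connected space $Q'(P*P)$. Up to homotopy these extend to the wedge. This gives $h:P_2\to P*P$ with $hi_1,hi_2$ conjugate to the two inclusions. Let $\mu:P\to P*P$ be obtained from $h$ and the pinch map. Its adjoint is the sum of the two classes in $\pi_k$. Each projection $P*P\to P$ kills one class and sends the other to the adjoint of $\id_P$. By (1.4)(i) and (1.3)(ii), $P$ is free in $V^{\BB}$.

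Since $p_*$ preserves semidirect products, (2.3) and \eqref{ab} give a split exact sequence
\begin{equation}\label{s3}
1\to\Hom(P,\Z/3)\to\pi_kQ'\Sy\to\Hom(P,\Z/2)\to1 .
\end{equation}
The splitting is induced by the inclusion $\Z/2\to\Sy$. Write $K=\Hom(P,\Z/3)$.

{\bf (a) Case $k=1$.} The inclusion $\Z/3\to\Sy$ is conjugate to its composite with inversion. By functoriality the same is true of $K\to\pi_1Q'\Sy$. So some $g\in\pi_1Q'\Sy$ acts on $K$ by inversion. For $x\in K$ we have $xgx^{-1}=gx^{-2}=gx$, so all elements of $gK$ are conjugate.

Let $\varphi:P\to\Z/2$ be the image of $g$. By adjunction and \eqref{s3}, the lifts of $\varphi$ to $\Sy$ form a single conjugacy class. A lift defined over an element of $\BB$ extends to a global lift, by using a fixed lift over the complement. Hence the hypothesis of (1.4)(ii) holds in $V^{\BB}$, and $P$ has rank at most $1$.

{\bf (b) Case $k\ge2$.} Let $U\in\BB$ be the truth value of $P\ne1$. By (1.4)(iii) and (1.3)(ii), there is a homomorphism $f:P_2\to\Sy$, surjective over $U$ and trivial over its complement, such that $fi_1$ and $fi_2$ are each conjugate to a homomorphism into $\Z/2$.

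The adjoint $S^k\vee S^k\to Q'\Sy$ is then given by two elements of $\pi_kQ'\Sy$ that are killed by $2$. This group is abelian, so by \eqref{s3} its $2$-torsion is exactly the image of $\pi_kQ'(\Z/2)$. The adjoint of $f$ therefore factors through $Q'(\Z/2)$. This means that $f$ is conjugate to a homomorphism into $\Z/2$, which forces $U=0$. As $p^*$ is conservative, $\lambda S^k=1$.

The last assertion follows from \eqref{adj}.
\end{pf}

\begin{stm}{Lemma (3.2)}
Let $q:\E'\to\E$ be a geometric morphism of Grothendieck toposes, with an isomorphism $q^*N\cong\ul\Z$. Let $\bar\Gamma\G$ be the image of $\Gamma\G$ in $\Gamma q^*\G$. There is a natural transformation $\gamma:\rho\to\bar\Gamma$ of functors $\Out(\E)\to\Out(\mathrm{Set})$ whose components are surjective.
\end{stm}

\begin{pf}
Choose a $q^*\G$-module $M'$ such that $\bar\Gamma\G$ acts faithfully on $\Gamma M'$, for instance the group ring of $q^*\G$. Put $M=q_*M'$. By \eqref{ab} we have $\rho M=\Hom(q^*N,M')=\Gamma M'$, naturally in $M'$. By (2.3), and because $M\rtimes\G\to\G$ is split, there is an exact sequence
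\begin{equation}\label{ext}
1\to\Gamma M'\to\rho(M\rtimes\G)\to\rho\G\to1 .
\end{equation}
So $\rho\G$ acts on $\Gamma M'$ by conjugation.

Let $j:QM\to Q(M\rtimes\G)$ be the natural map. Both spaces are aspherical. Regard an automorphism $\alpha$ of $\Gamma M'$ as a self-map of $QM$. Then $j\alpha=j$ in $\Hot$ if and only if $\alpha$ is conjugation by an element of $\rho(M\rtimes\G)$. By (2.3)(i) with $X=QM$, the same equation holds if and only if $\alpha$ is the action of an element of $\Gamma\G$. So the conjugation action is given by a surjection
\[
\gamma_{M'}:\rho\G\longrightarrow\bar\Gamma\G\subset\mathrm{Aut}(\Gamma M').
\]
Changing the representatives of the arrows in \eqref{ext} changes $\gamma_{M'}$ by an inner automorphism of $\bar\Gamma\G$.

Let $u:\G\to\G_1$ be a homomorphism, and let $M_1'$ be a module of the same kind for $\G_1$. Suppose first that there is a $u$-equivariant homomorphism $v:M'\to M_1'$ which is onto on global sections. The pair $(v,u)$ gives a map between the two sequences \eqref{ext}, commutative up to conjugation. We make it commute by adjusting first the middle arrow and then $\rho(u)$. For $x\in\rho\G$ and $m\in\Gamma M'$ we get
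\[
\gamma_{M_1'}(\rho(u)x)\cdot v(m)=v\bigl(\gamma_{M'}(x)\cdot m\bigr)=u(\gamma_{M'}(x))\cdot v(m).
\]
Hence $\gamma_{M_1'}\,\rho(u)=\bar\Gamma(u)\,\gamma_{M'}$. In general, apply this to the two projections of the $q^*\G$-module $M'\oplus M_1'$, over $\id_\G$ and over $u$. This shows that $\gamma$ is independent of the module and natural in $\G$.
\end{pf}

\begin{stm}{Proposition (3.3)}
(i) There is a decomposition $1=O_1\sqcup O_0$ in $\E$ such that $N\cong\ul\Z$ over $O_1$ and $N$ is trivial over $O_0$.

(ii) If $N\cong\ul\Z$, the transformation $\gamma$ for $q=\id$ gives a natural isomorphism $Q\G\cong B\Gamma\G$.
\end{stm}

\begin{pf}
Let $q$ be as in (3.2). By \eqref{adj}, the conjugacy classes of $\rho\G$ are the classes of homomorphisms $f:N\to\G$. Choose $s\in\Gamma N$ representing the image under $\gamma$ of the class of $\id_N$. By naturality, $\gamma$ sends the class of $f$ to the class of $f(s)$. Since $\gamma$ is onto for $\G=\ul\Z$, there is $f_0:N\to\ul\Z$ with $q^*(f_0(s))=1$. A surjective endomorphism of $\ul\Z$ is invertible, so $q^*f_0$ is an isomorphism.

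(i) Let $U\in\BB$ be the truth value of $p^*N\ne1$. By (3.1) and (1.3)(ii), we may take for $q$ the restriction of $p$ to $\Sh(\BB)/U$. Let $O_1$ be the summand of $1$ on which the section $f_0(s)$ of $\ul\Z$ equals $1$, and let $O_0$ be its complement. The section $p^*(f_0(s))$ equals $1$ over $U$. It equals $0$ over the complement of $U$, where $p^*N$ is trivial. Thus $p^*O_1=U$. Since $p^*$ is conservative, $f_0$ is an isomorphism over $O_1$ and $N$ is trivial over $O_0$.

(ii) For $q=\id$ the map $f_0$ is an isomorphism, so $s$ generates $N$. Then $f(s)$ is trivial only if $f$ is trivial, so $\gamma$ is injective. It is onto by (3.2), and $Q\G$ is aspherical by (3.1).
\end{pf}

\head{(4).--- THE OBJECTS $L(BG)$ AND $A\times\ul{BG}$ IN $n$-Ho-$\X$:}

We treat separately the two cases that appear in (3.3)(i).

\begin{stm}{Proposition (4.1)}
If $N$ is trivial, then $LX\cong A\times\ul{\pi_0X}$ naturally in $X$.
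\end{stm}

\begin{pf}
By (3.1) and \eqref{adj}, every $Q\G$ is contractible. Let $F=R_wW$ be any component of any $RW$. Let $\Z/2$ act on $Y'=W\times W$ by exchanging the factors, with quotient $Y$. Take $a'=(w,w)$, with image $a$. By (2.3)(ii), the map $F\times F=R_{a'}Y'\to R_aY$ is an isomorphism in $\Hot$. It is invariant under the exchange, so the exchange is homotopic to the identity of $F\times F$. The two projections to $F$ are then homotopic, and so $F$ is contractible. Thus $RY$ is naturally the discrete space $[A,Y]$, and the result follows from the uniqueness of adjoints.
\end{pf}

For the rest of this section we suppose that $N\cong\ul\Z$, and we identify $Q\G$ with $B\Gamma\G$ by (3.3)(ii). We first show that $R$ carries certain torsors to covering spaces, and that it respects the group actions.

\begin{stm}{Lemma (4.2)}
Let $M$ be a $\G$-module such that $\Gamma\G$ acts faithfully on $\Gamma M$. Let $\G$ act on an $n$-truncated object $Y''$, and let $Y$ be the quotient of $Y'=Y''\times BM$ by the diagonal action. Let $b'\in[A,Y']$ have trivial second component, and let $b$ be its image in $[A,Y]$. Then the natural map $\kappa:R_bY\to B\Gamma\G$ has a pointed representative such that, with $\chi=\pi_1(\kappa)$:

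(i) the map $j:F=R_{b'}Y'\to R_bY$ is equivalent to the covering defined by $\ker\chi$;

(ii) the image of $\chi$ is $\St(b')$, and the deck transformation $\delta_x$ defined by $x\in\pi_1R_bY$ equals $R(\chi(x))$ in $[F,F]$.
\end{stm}

\begin{pf}
Part (i) follows from (2.3)(ii), since $Q\G$ is aspherical. Our convention is that $\delta_x$ induces conjugation by $x$ on $\pi_1F$.

The projection $Y'\to BM$ is equivariant, so it gives a square
\[
\begin{array}{ccc}
\pi_1F&\longrightarrow&\pi_1R_bY\\[2pt]
{\scriptstyle t}\big\downarrow&&\big\downarrow\\[2pt]
\Gamma M&\longrightarrow&\rho(M\rtimes\G).
\end{array}
\]
We choose the right-hand arrow in its conjugacy class so that the square commutes. Let $\chi$ be its composite with the homomorphism $\rho(M\rtimes\G)\to\Gamma\G$ that describes conjugation on $\Gamma M$. By the construction of $\gamma$, this $\chi$ represents $\kappa$. The map $t$ is onto, because $QM$ is a factor of $F$.

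A self-map $\phi$ of $F$ satisfies $j\phi=j$ in $\Hot$ if and only if it is homotopic to some $\delta_x$, because the covering is connected and regular. By (2.3)(i) with $X=F$, the same equation holds if and only if $\phi=R(s)$ for some $s\in\St(b')$. It remains to see that $\delta_x=R(s)$ implies $\chi(x)=s$. The square gives $t\,(\delta_x)_*=\chi(x)\,t$, and equivariance gives $t\,R(s)_*=s\,t$. Since $t$ is onto and the action is faithful, $\chi(x)=s$.
\end{pf}

For an ordinary group $G$, let $d:G\to\Gamma\ul G$ be the canonical homomorphism. Let $c:L(BG)\to B\ul G$ be adjoint to $Bd:BG\to B\Gamma\ul G=Q\ul G$. The map $c$ is natural in the object $BG$ of $\Hot$.

\begin{stm}{Proposition (4.3)}
The map $(\varepsilon,c):L(BG)\to A\times\ul{BG}$ is an isomorphism.
\end{stm}

\begin{pf}
Let $r:T\to L(BG)$ be the torsor classified by $c$. Since $c\iota$ is trivial, $\iota$ lifts to a map $a:A\to T$. Put $e=\varepsilon r$. In $\cH$ we have $ea=\id_A$, and $eg=e$ for all $g\in G$. The map $e$ is the pullback of $(\varepsilon,c)$ along the effective epimorphism $1\to B\ul G$. So it suffices to prove that $ae=\id_T$ in $\cH$.

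(1) \emph{A wreath product.} Let $T^G$ be the $G$-object coinduced from the underlying object of $T$. It is the product of copies of $T$ indexed by $G$, with $\mathrm{pr}_h\circ g=\mathrm{pr}_{hg}$. In the same way let $M=\ul\Z^G$ be the coinduced module. The characteristic function of $1\in G$ has trivial stabilizer in $\Gamma\ul G$, so this group acts faithfully on $\Gamma M$. Put $Y'=T^G\times BM$, and let $Y$ be its quotient by $G$. This object is $n$-truncated because $n\ge1$.

By the universal property of coinduction, any map $f:T\to T$ gives an equivariant map
\[
\hat f=\bigl((fh)_{h\in G},\,*\bigr):T\longrightarrow Y'.
\]
On quotients we get a map $\bar f:L(BG)\to Y$ over $B\ul G$. Its adjoint $\sigma_f:BG\to RY$ lands in the component indexed by the image of $\hat fa$, and it satisfies $\kappa\sigma_f=Bd$. Put
\[
b'=\widehat{\id}\,a=\bigl((ha)_{h\in G},\,*\bigr),
\]
and let $b$, $F$, $\chi$ be as in (4.2).

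(2) \emph{The class $b'$ is fixed by $\Gamma\ul G$.} Since $\kappa\sigma_{\id}=Bd$, the image of $\chi$ contains a conjugate $u\,d(G)\,u^{-1}$ with $u\in\Gamma\ul G$. By (4.2)(ii), the class $u^{-1}b'$ is fixed by $G$.

A class fixed by $G$ is fixed by every $s\in\Gamma\ul G$. Indeed, $s$ determines a decomposition $1=\coprod_gU_g$ with $s=g$ over $U_g$, and $[A,Y']=\prod_g[A\times U_g,Y']$. Hence $b'=u^{-1}b'$, and $\St(b')=\Gamma\ul G$.

In particular $\chi$ is onto, and $ha=a$ in $\cH$ for all $h\in G$. The maps $ha$ together form the pullback $A\times\ul G\to T$ of $\iota$, which is an effective epimorphism by (2.1). So $a$ induces an epimorphism $1=\tau_0A\to\tau_0T$, and therefore $\tau_0T=1$.

(3) \emph{Only one class $\sigma\in[BG,R_bY]$ satisfies $\kappa\sigma=Bd$.} By (4.2) and (2), the homotopy fibre of $\kappa$ is the covering space $F$, with $\Gamma\ul G$ acting by deck transformations. So the space of homotopy lifts of $Bd$ through $\kappa$ is the space $F^{hG}$ of homotopy fixed points, with $G$ acting through $d$.

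The functors $R$ and $Q$ preserve products, so $F\cong F_0^G$ in $\Hot$, where $F_0=R_aT\times Q\ul\Z$. By (4.2)(ii), the deck transformation of $g\in G$ is homotopic to the corresponding permutation of the factors. Let $\mathrm{ev}:F\to F_0$ represent the projection with index $1$. Then
\[
z\longmapsto\bigl(\mathrm{ev}(gz)\bigr)_{g\in G}
\]
is a strictly equivariant map from $F$ to the coinduced $G$-space $F_0^G$, and it is a weak equivalence. Thus $F^{hG}\simeq F_0$, which is connected.

(4) \emph{End of the proof.} We have $aeh=ae=hae$ for all $h\in G$, so $\widehat{ae}=b'e$ in $\cH$. Hence $\widehat{ae}\,a=b'$, and $\sigma_{ae}$ lands in $R_bY$. By (3) we get $\sigma_{ae}=\sigma_{\id}$. So $\widehat{\id}$ and $b'e$ have the same image in $[T,Y]$. By \eqref{lift} they differ by an element of $\Gamma\ul G$, and by (2) they are equal. Their components with index $1$ give $\id_T=ae$.
\end{pf}

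\head{Conclusion and proof of Theorem (0):}

(i) For a space $X$ put $L_{A_1,A_0}X=(A_1\times\ul{\tau_nX})\sqcup(A_0\times\ul{\pi_0X})$. For $Y$ in $\cH$ the space $\Map(A_1,Y)$ is $n$-truncated, and
\[
[L_{A_1,A_0}X,Y]=\bigl[X,\ \Map(A_1,Y)\times[A_0,Y]\bigr].
\]
So these functors have the stated right adjoints.

Conversely, let $L:\Hot\to\cH$ be any left adjoint. By (2.2) we may assume that $\tau_0L(*)=1$. The decomposition in (3.3)(i) splits $\X$ as $\X_{/O_1}\times\X_{/O_0}$. It splits $L$ into two left adjoints, and $A$ as $A_1\sqcup A_0$. The construction of $N$ respects this splitting. By (4.3), the first left adjoint is naturally isomorphic to $X\mapsto A_1\times\ul{\tau_nX}$ on the spaces $BG$, and so on all spaces by (1.2). By (4.1), the second is $X\mapsto A_0\times\ul{\pi_0X}$. Thus
\begin{equation}\label{all}
\text{every left adjoint }\Hot\to\HoX n\text{ is isomorphic to some }L_{A_1,A_0}.
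\end{equation}

By Tamsamani's theorem we may identify $\HoGr n$ with the reflective subcategory $\HoTop n$ of $\Hot$. Given a left adjoint on this subcategory, apply \eqref{all} to its composite with $\tau_n$, and restrict.

For uniqueness, note that a projection $D\times\ul{S^1}\to D$ is an isomorphism only if $D=\emptyset$. Indeed, taking loops over $D$ shows that $D\times\ul\Z\to D$ is then an isomorphism. So $A_0$ is the largest summand of $L(*)$ over which $LS^1\to L(*)$ is an isomorphism, and $A_1$ is its complement.

(ii) Let $\theta:L_{A_1,A_0}\to L_{A_1',A_0'}$ be a natural transformation, and let $f$ be its value at the point. For connected $X$, the map $\theta_X$ commutes with $\iota$ and $\varepsilon$. The map $\iota$ of the source is invertible over $A_0$, and the map $\varepsilon$ of the target is invertible over $A_0'$. So $\theta_X=\iota f\varepsilon$ over the complement of $E=A_1\cap f^{-1}(A_1')$.

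Over $E$, the first component of $\theta_{BG}$ is $f\varepsilon$. The second is a natural map $BG\to\Map(E,B\ul G)$, which lands in the trivial component by naturality for $*\to BG$. It therefore amounts to a family of homomorphisms
\[
\eta_G:G\longrightarrow[E,\ul G],
\]
defined and natural up to conjugation. Put $m=\eta_\Z(1)\in[E,\ul\Z]$, and let $C$ be the summand of $E$ where $m\ne0$. To determine $\eta$, we may decompose $E$ and assume that $m$ is a constant integer. By naturality, $\eta_G(g)$ is then conjugate to $g^m$ for every $g\in G$.

If $m=0$, every $\eta_G$ is trivial. If $m\ne0$, take $M=\Z[G]$. Choose the representative of $\eta_{M\rtimes G}$ so that its restriction to $M$ is $\eta_M$, which is multiplication by $m$. On quotients it induces a representative of $\eta_G$, and
\[
\eta_G(g)\cdot(mx)=m\,(g\cdot x)\qquad(g\in G,\ x\in M).
\]
Taking $x=1$ gives $\eta_G(g)=g$.

So $\theta$ agrees with the transformation attached to $(f,C)$ on the spaces $BG$, and hence everywhere by (1.2). Conversely, the transformation attached to any pair $(f,C)$ has value $f$ at the point, and its invariant $m$ is the characteristic function of $C$. This proves the bijection.\hfill$\diamondsuit$

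\medskip
\noindent{\bf Proof of Corollary (0.1):} For (a), (b) and (c), take for $\X$ the $\infty$-topos of spaces, and identify $\HoGr n$ with $\HoTop n$.

(a) If $A_1\sqcup A_0=*$, the functor is $\id$ or $\pi_0$. The endomorphisms of $\id$ correspond to $C=*$ and $C=\emptyset$. The second is null on $S^1$, so it is not invertible.

(b) The reflector, regarded as an endofunctor, is left adjoint to the coreflector and preserves the point. By (a) it is $\id$ or $\pi_0$, and the subcategory is its essential image.

(c) Let $\otimes$ be biclosed, with unit $I$. Since $*\otimes I\cong *$, the space $I$ is nonempty. So $*\otimes *$ is a retract of $*\otimes I$, and it is a point. By (a), the functor $-\otimes *$ is $\id$ or $\pi_0$.

Suppose it is $\pi_0$. Then for each connected $X$ the functor $X\otimes-$ preserves the point, so by (a) the space $X\cong X\otimes I$ is isomorphic to $I$ or to $\pi_0I$. This is impossible, since there are infinitely many connected $1$-types. Hence $-\otimes *\cong\id$, and $I\cong I\otimes *\cong *$.

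The projections now give a natural map $X\otimes Y\to X\times Y$. Fix a connected $X$ and apply Theorem (0)(ii) in the variable $Y$. The map $f$ is an isomorphism. The projection $X\otimes S^1\to S^1$ has a section, so it is not null, and therefore $C\ne\emptyset$. Thus $C$ is the whole of $X\otimes *$, and $X\otimes Y\to X\times Y$ is an isomorphism. Both sides preserve coproducts in $X$, so this holds for all $X$.

(d) By \eqref{all}, the composite of the given functor with $\Hot\to\HoGr m$ is some $L_{A_1,A_0}$. It inverts $K(\Z,m+1)\to *$, and $m+1\le n$. Taking loops $m+1$ times over $A_1$ shows that $A_1\times\ul\Z\to A_1$ is an isomorphism. So $A_1=\emptyset$.\hfill$\diamondsuit$

\medskip
\noindent{\bf Remark:} Two natural weakenings of the hypotheses of Theorem (0) fail for every $n\geq1$. First, it is not enough that the functor preserve coproducts. The functor that replaces each component $X$ of a space by $K(H_1X,1)$ preserves coproducts and the point, and it is neither $\id$ nor $\pi_0$. Second, it is not enough that $\X$ be presentable. The functor $H_1$ to abelian groups has the right adjoint $M\mapsto K(M,1)$. It sends the point to the initial object, but it is not constant.

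\bigskip
\begin{center}{\bf BIBLIOGRAPHICAL REFERENCES}\end{center}

\begin{itemize}
\item[{\bf [Be]}] {\bf J. L. Bell:} {\it Set theory: Boolean-valued models and independence proofs}, third edition, Oxford University Press, 2005.
\item[{\bf [BP]}] {\bf D. Blanc, S. Paoli:} {\it Segal-type algebraic models of $n$-types}, Algebr. Geom. Topol. 14 (2014); arXiv:1204.5101.
\item[{\bf [Ci]}] {\bf D.-C. Cisinski:} {\it Propri\'et\'es universelles et extensions de Kan d\'eriv\'ees}, Theory Appl. Categ. 20 (2008), 605--649.
\item[{\bf [Du]}] {\bf D. Dugger:} {\it Universal homotopy theories}, Adv. Math. 164 (2001), 144--176.
\item[{\bf [Ei]}] {\bf S. Eilenberg:} {\it Abstract description of some basic functors}, J. Indian Math. Soc. 24 (1960), 231--234.
\item[{\bf [Gr]}] {\bf A. Grothendieck:} {\it Pursuing Stacks}, 1983; arXiv:2111.01000.
\item[{\bf [HH]}] {\bf J.-C. Hausmann, D. Husemoller:} {\it Acyclic maps}, Enseign. Math. 25 (1979), 53--75.
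\item[{\bf [He]}] {\bf A. Heller:} {\it Homotopy theories}, Mem. Amer. Math. Soc. 71, no. 383, 1988.
\item[{\bf [Ka]}] {\bf D. M. Kan:} {\it On monoids and their dual}, Bol. Soc. Mat. Mexicana 3 (1958), 52--61.
\item[{\bf [KT]}] {\bf D. M. Kan, W. P. Thurston:} {\it Every connected space has the homology of a $K(\pi,1)$}, Topology 15 (1976), 253--258.
\item[{\bf [Lu]}] {\bf J. Lurie:} {\it Higher topos theory}, Annals of Mathematics Studies 170, Princeton University Press, 2009.
\item[{\bf [MM]}] {\bf S. Mac Lane, I. Moerdijk:} {\it Sheaves in geometry and logic}, Springer, 1992.
\item[{\bf [Si]}] {\bf C. Simpson:} {\it Homotopy theory of higher categories}, Cambridge University Press, 2012; arXiv:1001.4071.
\item[{\bf [Ta]}] {\bf Z. Tamsamani:} {\it \'Equivalence de la th\'eorie homotopique des $n$-groupo\"{\i}des et celle des espaces topologiques $n$-tronqu\'es}, arXiv preprint, July 1996.
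\item[{\bf [TV]}] {\bf B. To\"en, G. Vezzosi:} {\it Segal topoi and stacks over Segal categories}, arXiv:math/0212330.
\item[{\bf [Wa]}] {\bf C. E. Watts:} {\it Intrinsic characterizations of some additive functors}, Proc. Amer. Math. Soc. 11 (1960), 5--8.
\end{itemize}

\end{document}
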